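\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\supp}{\operatorname{supp}}
\def\cala{{\mathcal A}}
\def\cale{{\mathcal E}}
\def\calm{{\mathcal M}}
\def\calo{{\mathcal O}}
\def\sfe{\mathsf{E}}
\def\sfk{\mathsf{K}}
\def\sfl{\mathsf{L}}
\def\sfr{\mathsf{R}}
\def\sft{\mathsf{T}}
\def\eps{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newenvironment{proof}{{\noindent\bf Proof:}}{\hfill$\Box$\bigskip}
\numberwithin{equation}{section}

\title{Exact Asymptotics for $N$-Term Approximation by Spherical Basis Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the exact asymptotic behavior of the $L^p$ error, $1\le p\le\infty$, in approximating a function on the $n$-sphere by $N$ spherical basis functions of finite order, with unrestricted centers and coefficients. For every potential of a finite measure, the normalized error tends to a universal constant times an explicit quasi-norm of the density of the measure, and the best centers have an explicit limiting distribution. We obtain similar limits for nonnegative coefficients and, in $L^2$, for equal ones. For these two classes we compute the $L^2$ constant when $n=8$ or $24$. As applications, optimal quadrature errors in Sobolev spaces and the minimal $L^2$ cap discrepancy have asymptotic constants in every dimension, and the conjectured second term for maximal sums of distances is established on $\sph^8$ and $\sph^{24}$.
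\end{abstract}

\section{Introduction}

A function on the unit sphere $\sph^n\subset\RR^{n+1}$, $n\ge2$, is often modeled by a network of spherical basis functions (SBFs),
\[
g(x)=\sum_{\xi\in X}a_\xi\,\phi(x\cdot\xi).
\]
The cost of such a model is the number $N$ of centers in $X$. When the centers may be chosen freely, the basic questions are how small the error can be made with $N$ of them, and where they should be put.

Mhaskar, Narcowich, Prestin and Ward \cite{MNPW} developed an $L^p$ theory for the kernels
\begin{equation}\label{class}
\phi=G_\beta+G_\beta\ast\psi,\qquad \psi\in L^1,
\end{equation}
where $G_\beta$ has Fourier-Legendre coefficients $(\ell+\frac{n-1}2)^{-\beta}$. Up to normalization and a polynomial, this class contains the thin-plate splines and many Wendland functions. Their direct theorem gives the error $\calo(N^{-\beta/n})$ for quasi-uniform centers. Their inverse theorems, as they point out, measure complexity by the separation of the centers rather than by their number. Recent saturation theorems \cite{Wenzel} also assume quasi-uniformity. For free centers in $\RR^n$, DeVore and Ron \cite{DR} obtained rates in terms of $N$ under much weaker smoothness assumptions. All of these results concern orders of magnitude.

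Exact answers are classical for univariate splines with free knots \cite{BS,BH} and for quantization, where they are given by Zador's theorem \cite{GL,Gruber}. Those problems are local. For a network, each coefficient affects the error everywhere, the coefficients obey no a priori bound, and the centers may coalesce.

We have three aims. First, let $1\le p\le\infty$ and $\beta>n/p'$, which is the condition for $\phi$ to be in $L^p$. Let $f=\phi\ast\nu$, where $\nu$ is any finite signed measure, and let $\sigma_N(\nu)$ be the $L^p$ distance from $f$ to the set of all networks with at most $N$ centers. We prove that
\begin{equation}\label{main}
\lim_{N\to\infty}N^{\beta/n}\sigma_N(\nu)=\kappa\,\|\nu'\|_\tau,\qquad \frac1\tau=\frac\beta n+\frac1p .
\end{equation}
Here $\nu'$ is the density of the absolutely continuous part of $\nu$, and $\kappa>0$ depends only on $n,\beta,p$. The centers of asymptotically best networks have limiting density proportional to $|\nu'|^\tau$.

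Second, we treat restricted coefficients. Formula (\ref{main}) holds with a constant $\kappa^+$ for nonnegative coefficients, when $\nu$ is a positive continuous function. It holds with a constant $\kappa^=$ for equal coefficients, when $p=2$ and $\nu$ is the volume. For $p=2$ and $n=8,24$ we show that
\[
\kappa^+=\kappa^==(2\pi)^{-\beta}\zeta_\Lambda(2\beta)^{1/2},
\]
where $\zeta_\Lambda$ is the Epstein zeta function of the $E_8$ or the Leech lattice.

Third, we apply these formulas to problems in which, to our knowledge, the order was known but the existence of a limit was not. One is optimal quadrature in Sobolev spaces on manifolds \cite{Brandolini,BSSW}. Another is the maximum of $\sum_{i,j}|\xi_i-\xi_j|^\alpha$, $0<\alpha<2$, over $N$ points of $\sph^n$. The order of its second term was found by Stolarsky, Beck and Wagner \cite{Stolarsky,Beck,Wagner}. That this term has an asymptotic coefficient was conjectured in \cite{RSZ} for $n=2$, and in \cite{BHS} for all $n$, with a predicted value when $n=2,4,8,24$. We prove existence for all $n$ and confirm the value for $n=8,24$.

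Section~\ref{background} fixes notation, describes the kernels and defines the constants. Section~\ref{approximation} contains the approximation and localization estimates, and section~\ref{equal} the further tools needed for equal coefficients. They are combined in section~\ref{theorems}, where the main theorems are stated and proved.

\paragraph{Strategy} Write a network as $\phi\ast\mu_N$, with $\mu_N$ a discrete measure. We never estimate its coefficients. We use only that the normalized error
\[
U_N=N^{\beta/n}\phi\ast(\nu-\mu_N)
\]
is bounded in $L^p$. If $\nu-\mu_N$ is cut off smoothly and carried to a flat torus, then $U_N$ is cut off and carried along with it, up to a small operator and a \emph{compact} one. A precompact family of normalized errors can be removed with a negligible number of extra centers. Pieces of good networks can therefore be exchanged between the sphere and the torus, in both directions, with no asymptotic loss. On the torus the problem is self-similar.

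Cutting off destroys equality of the coefficients. We restore it by a rounding procedure, on cells whose size adapts to $U_N$, so that no separation or covering property of the centers is needed.

\section{Background}\label{background}

\subsection{Manifolds and measures}

Since the proofs move between the sphere and the torus, we work on a compact, connected, smooth Riemannian manifold $M$ without boundary, of dimension $n\ge2$. The distance is $d$, and $|E|$ is the volume of $E$. Throughout, $1\le p\le\infty$, $\beta>n/p'$, and $\tau$ is as in (\ref{main}); thus $0<\tau<1$. For $p=\infty$, the space $L^p$ means $C(M)$. We write $|\cdot|_p$ for the $\ell^p$ norm and $\calm$ for the Hardy-Littlewood maximal operator.

\paragraph{Measures.} Measures are real and finite, with total variation $\|\nu\|$. A function is identified with the measure of which it is the density, so $1$ denotes the volume. The density of the absolutely continuous part of $\nu$ is $\nu'$. Almost every $x$ is a \emph{Lebesgue point} of $\nu$: the variation of $\nu-\nu'(x)$ on $B(x,r)$ is $o(r^n)$. The push-forward under a map $F$ is $F_*\nu$. A \emph{cutoff} is a smooth, compactly supported function with values in $[0,1]$.

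\paragraph{Charts.} A \emph{chart at $x$} is a diffeomorphism $F$ from a neighborhood of $x$ into $\RR^n$ such that $F(x)=0$ and $dF(x)$ is an isometry. If $p=1$ or $\infty$, we require charts to be conformal, and \emph{we assume that $M$ has such a chart at each point}. This holds for spheres, by stereographic projection, for flat tori, and for all surfaces. If $p=2$, we may use volume preserving charts: in normal coordinates with volume density $J$, replace $y_1$ by $\int_0^{y_1}J\,dy_1$.

A diffeomorphism $F$ is an \emph{$\eps$-similarity of ratio $s$} if the singular values of $s^{-1}dF$ lie in $[1-\eps,1+\eps]$, and if it is conformal when $p=1$ or $\infty$. We regard $Q=(-\frac12,\frac12)^n$ as a subset of $\TT^n=\RR^n/\ZZ^n$.

\subsection{Potential operators and SBFs}\label{operators}

A \emph{potential operator} is an operator $\sft=(I+\sfk)\sft_0$ of the following kind. The factor $\sft_0$ is a real, classical pseudo-differential operator on $M$ with principal symbol $|\omega|^{-\beta}$, and it is bijective on $C^\infty(M)$. The operator $\sfk$ is compact on $L^p$, and $I+\sfk$ is invertible. In particular, $\sft C^\infty$ is dense in $L^p$.

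We use the standard pseudo-differential calculus \cite{Shubin}, together with the following kernel estimate \cite[Chapter VI, \S4]{Stein}. The kernel of an operator of order $\gamma$ is a sum $\sum_{k\ge0}K_k$, where for all $j$ and $A$,
\begin{equation}\label{dyadic}
|\nabla^j_{x,y}K_k(x,y)|\le C_{j,A}\,2^{k(n+\gamma+j)}\bigl(1+2^kd(x,y)\bigr)^{-A}.
\end{equation}
Since $\beta>n/p'$, it follows that $\xi\mapsto\sft\delta_\xi$ is continuous from $M$ to $L^p$, and that $\|\sft\nu\|_p\le C\|\nu\|$. It also follows, for every $1\le p\le\infty$, that a bounded family of operators of order $-1$ maps the unit ball of $L^p$ into a fixed compact set.

\paragraph{The sphere.} Let $\lambda_n=\frac{n-1}2$ and $\sfl_n=(\lambda_n^2-\Delta)^{1/2}$. If $\phi$ has the form (\ref{class}) and no coefficient $\hat\phi(\ell)$ vanishes, then $\sft\nu=\phi\ast\nu$ is a potential operator. Indeed, take $\sft_0=\sfl_n^{-\beta}$. Convolution with $\psi$ is a norm limit of convolutions with polynomials, so it is compact, and the Fredholm alternative gives invertibility, as in \cite[\S6.2]{MNPW}.

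A kernel has the form (\ref{class}) whenever $(\ell+\lambda_n)^\beta\hat\phi(\ell)$ has an asymptotic expansion $1+\sum_{j\ge1}c_j(\ell+\lambda_n)^{-j}$. In that case $\psi$ is a finite combination of the $G_j$ plus a continuous function.

\paragraph{The torus.} On $\TT^n$ we always use the operator $\sft_\flat$ that fixes constants and multiplies $e^{2\pi ik\cdot x}$ by $|2\pi k|^{-\beta}$ for $k\ne0$. Given $\mu=\sum a_j\delta_{\xi_j}$ of mass $1$ and an integer $k\ge1$, let $\mu^{(k)}$ have mass $k^{-n}a_j$ at each solution of $kx=\xi_j$. Comparing Fourier coefficients gives
\begin{equation}\label{tile}
\sft_\flat(1-\mu^{(k)})(x)=k^{-\beta}\,\sft_\flat(1-\mu)(kx).
\end{equation}

\subsection{Errors and constants}

Let $\cala_N$ be the set of measures supported on at most $N$ points, and $\cala_N^+$ the set of nonnegative ones. Let $\cala_N^=$ consist of the measures $\frac{|M|}N\sum_{j=1}^N\delta_{\xi_j}$, with repetitions allowed. Define
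\[
\sigma_N(\nu)=\inf_{\mu\in\cala_N}\|\sft(\nu-\mu)\|_p ,
\]
and define $\sigma_N^+(\nu)$ in the same way with $\cala_N^+$. For $p=2$, let $\sigma_N^=$ be the minimum of $\|\sft(1-\mu)\|_2$ over $\cala_N^=$. The constant in (\ref{main}) is
\begin{equation}\label{kappa}
\kappa=\inf\bigl\{N^{\beta/n}\|c+\sft_\flat(1-\mu)\|_{L^p(\TT^n)}:\ N\ge1,\ \mu\in\cala_N,\ \mu(\TT^n)=1,\ c\in\RR\bigr\}.
\end{equation}
The constants $\kappa^+$ and $\kappa^=$ are defined with $\cala_N^+$ and $\cala_N^=$ in place of $\cala_N$. When $p=2$, the best $c$ is $0$.

\begin{lemma}\label{kappa_lem}
We have $\kappa>0$. On the torus, $\liminf N^{\beta/n}\sigma_N(1)\ge\kappa$ and $\liminf N^{\beta/n}\sigma^+_N(1)\ge\kappa^+$.
\end{lemma}

\begin{proof}
Let $u=c+\sft_\flat(1-\mu)$ be as in (\ref{kappa}). Divide $\TT^n$ into $k^n\ge2N$ equal cubes, with $k\le CN^{1/n}$. Put a scaled copy of a fixed cutoff in each cube whose interior contains no atom of $\mu$, and let $v$ be the sum. On $\RR^n$, the image of a cutoff under $(-\Delta)^{\beta/2}$ is $\calo((1+|x|)^{-n-\beta})$. Hence $|(-\Delta)^{\beta/2}v|\le Ck^\beta$, and
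\[
C^{-1}\le\int v\,d(1-\mu)=\int u\,(-\Delta)^{\beta/2}v\le Ck^\beta\|u\|_p .
\]
For the other statements, let $u=\sft_\flat(1-\mu)$ have small norm. The mass $a=1-\int u$ of $\mu$ is then close to $1$, and $u/a$ differs from $\sft_\flat(1-\mu/a)$ by a constant.
\end{proof}

\section{Approximation}\label{approximation}

\subsection{Jackson estimates}

Fix an integer $m>\beta+1$. In this section and the next, a \emph{polynomial} is one of degree less than $m$, either in normal coordinates or in coordinates from a fixed finite atlas.

\begin{lemma}\label{molecule}
Let $B_j$ be finitely many small closed balls, with centers $x_j$ and radii $r_j$, such that no point lies in more than $A$ of the balls $2B_j$. If $p=\infty$, suppose that the radii are equal. If the measure $e_j$ is supported in $B_j$ and annihilates polynomials, then
\[
\Bigl\|\sft\sum_je_j\Bigr\|_p\le C_A\,\Bigl|\bigl(r_j^{\beta-n/p'}\|e_j\|\bigr)_j\Bigr|_p .
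\]
\end{lemma}

\begin{proof}
We may take $\sft=\sft_0$. Fix $j$, and write $r=r_j$ and $d=d(x,x_j)$. If $2^kr\le1$, then Taylor's formula and (\ref{dyadic}) bound the contribution of $K_k$ to $\sft e_j(x)$ by
\[
C\|e_j\|2^{k(n-\beta)}(2^kr)^m(1+2^kd)^{-n-1}
\le C\|e_j\|r^{\beta-n}(2^kr)^{m-\beta-1}(1+d/r)^{-n-1}.
\]
By (\ref{dyadic}) alone, the sum of the terms with $2^kr>1$ has $L^p$ norm at most $C\|e_j\|r^{\beta-n/p'}$, and it is bounded by $C\|e_j\|r^{\beta+1}d^{-n-1}$ outside $2B_j$. Therefore
\[
|\sft e_j|\le f_j+Cc_jw_j,\qquad c_j=\|e_j\|r_j^{\beta-n},\quad w_j=(1+d(\cdot,x_j)/r_j)^{-n-1},
\]
where $f_j$ is supported in $2B_j$ and $\|f_j\|_p\le C\|e_j\|r_j^{\beta-n/p'}$. Bounded overlap takes care of $\sum f_j$. For $v\ge0$ we have $\int w_jv\le C\int_{B_j}\calm v$. If $p<\infty$, duality and the maximal theorem then give
\[
\Bigl\|\sum c_jw_j\Bigr\|_p\le C\Bigl\|\sum c_j\chi_{B_j}\Bigr\|_p\le C_A|(c_jr_j^{n/p})_j|_p .
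\]
If $p=\infty$, the radii are equal and $\sum w_j\le C_A$.
\end{proof}

The next proof uses an adaptive partition in the manner of Birman and Solomyak \cite{BirSol}.

\begin{prop}\label{jackson}
For every measure $\nu$, $\sigma_N(\nu)\le C\|\nu\|N^{-\beta/n}$. The same bound holds for $\sigma_N^+(\nu)$ if $\nu\ge0$. If $\nu$ is singular, then $\sigma_N(\nu)=o(N^{-\beta/n})$.
\end{prop}

\begin{proof}
Since $\sigma_{N_1+N_2}(\nu_1+\nu_2)\le\sigma_{N_1}(\nu_1)+\sigma_{N_2}(\nu_2)$, and likewise for $\sigma^+$, we may assume that $\nu$ is a probability measure on a half-open unit cube in one coordinate system. Put $a=\beta-n/p'>0$. Let $r$ be a dyadic length for which at most $N$ dyadic cubes of side $r$ have positive mass.

Start with those cubes. For $k=0,1,\dots$, split a cube of side $2^{-k}r$ into its $2^n$ children if its mass exceeds $t_k=2^{ak/2}/N$. At most $1/t_k$ cubes are split at level $k$, so the process ends with at most $CN$ cubes. On each final cube, Carath\'eodory's theorem lets us replace $\nu$ by a nonnegative measure with boundedly many atoms in the closed cube and the same integrals of polynomials.

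The masses of the final cubes at level $k$ are at most $t_k$ and have sum at most $1$. Their $\ell^p$ norm is thus at most $t_k^{1/p'}$. Applying Lemma~\ref{molecule} at each level gives
\[
\sigma^+_{CN}(\nu)\le C\sum_{k\ge0}(2^{-k}r)^at_k^{1/p'}\le Cr^aN^{-1/p'}=C(rN^{1/n})^aN^{-\beta/n}.
\]
We can always take $r\le2N^{-1/n}$, which gives the first two statements. If $\nu$ is carried by a compact null set, we can take $r=o(N^{-1/n})$. Any singular measure is a limit of such measures in total variation, so the last statement follows from the first.
\end{proof}

We now show that a precompact part of the normalized error costs nothing.

\begin{lemma}\label{completion}
Let $\nu=\nu_0+\nu_1$, and let $N\to\infty$ along some sequence. Suppose that $\mu_N\in\cala_N$ and
\[
N^{\beta/n}\sft(\nu_0-\mu_N)=V_N+R_N,
\]
where $\{R_N\}$ is precompact in $L^p$. Then for every $\eta>0$,
\[
\limsup N^{\beta/n}\sigma_{\lceil(1+\eta)N\rceil}(\nu)\le\limsup\|V_N\|_p+C\eta^{-\beta/n}\|\nu_1'\|_1 ,
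\]
with $C$ depending only on $\sft$ and $p$. The same holds for $\sigma^+$ if $\mu_N\ge0$ and $\nu_1$ is a function bounded below by a positive constant.
\end{lemma}

\begin{proof}
Given $\eps>0$, choose $v_N$ from a fixed finite set of smooth functions so that $\|R_N-\sft v_N\|_p\le\eps$. Approximate $\gamma_N=\nu_1+N^{-\beta/n}v_N$ by a measure $\tilde\mu_N$, applying Proposition~\ref{jackson} with $\lfloor\eta N/2\rfloor$ atoms to each of its absolutely continuous and singular parts. The estimate follows from
\[
N^{\beta/n}\sft(\nu-\mu_N-\tilde\mu_N)=V_N+(R_N-\sft v_N)+N^{\beta/n}\sft(\gamma_N-\tilde\mu_N).
\]
In the second case, $\gamma_N\ge0$ for large $N$, so we may take $\tilde\mu_N\ge0$.
\end{proof}

\subsection{Localization}

\begin{lemma}\label{transplant}
Let $\sft$ and $\widetilde\sft$ be potential operators on $M$ and $\widetilde M$. Let $F$ be an $\eps$-similarity of ratio $s$, $\eps\le\frac12$, from an open set $O\subset M$ into $\widetilde M$, where either $O$ or $F(O)$ is a subset of $Q\subset\TT^n$. Let $\theta$ be a cutoff in $O$. There are a bounded operator $\sfe$ and a compact operator $\sfr$ such that, for every measure $e$ and with $U=\sft e$,
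\begin{equation}\label{transplant_eq}
s^{n-\beta}\,\widetilde\sft F_*(\theta e)=(\theta U+\sfe U)\circ F^{-1}+\sfr U .
\end{equation}
Here $\sfe U$ is supported in $\supp\theta$, and $\|\sfe U\|_p\le C_{n,\beta,p}\,\eps\|U\|_{L^p(O)}$. If $\theta$ is fixed and $(F,s)$ runs through a sequence converging in $C^\infty(O)\times(0,\infty)$, then the operators $\sfr$ map the unit ball of $L^p$ into one compact set.
\end{lemma}

\begin{proof}
The factors $I+\sfk$ and their inverses differ from the identity by compact operators. They affect only $\sfr$, so we omit them. The left side of (\ref{transplant_eq}) is $s^{n-\beta}\widetilde\sft F_*(\theta\sft^{-1}U)$. Away from $F(\supp\theta)$, this is a smoothing operator applied to $U$. Near that set, after composition with $F$, it is a classical operator of order $0$ with principal symbol
\[
\theta(x)\,|\det A|^{-1}\bigl(|\omega|/|A^{-T}\omega|\bigr)^\beta=\theta(x)\bigl(1+b(x,\omega)\bigr),\qquad A=s^{-1}dF(x).
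\]
If $F$ is conformal, then $b$ is independent of $\omega$ and $|b|\le C\eps$. We let $\sfe$ be multiplication by $\theta b$.

Otherwise $1<p<\infty$. Use the coordinates on $O$ that come from $Q$, divided by $s$ if $Q$ contains $F(O)$. In them the metric is uniformly comparable to the Euclidean one. The function $b$ is homogeneous of degree $0$ in $\omega$, and $|\partial_\omega^\alpha b|\le C_\alpha\eps$ for $|\omega|=1$. Expand $b=\sum b_j(x)Y_j(\omega/|\omega|)$ in spherical harmonics, as in \cite{CZ}. The numbers $\eps^{-1}\|b_j\|_\infty$ decay faster than any power of $j$, while the $L^p$ multiplier norms of the $Y_j$ grow polynomially, by Mikhlin's theorem. Thus $b(x,D)$, smoothly truncated near $\omega=0$, has norm at most $C_{n,\beta,p}\eps$. Take $\sfe=\theta\,b(x,D)\,\theta_1$, where $\theta_1$ is a cutoff in $O$ equal to $1$ near $\supp\theta$.

In both cases the remainder has order $-1$. Its symbol estimates involve only bounds for $F$, $F^{-1}$ and their derivatives on compact sets. The compactness statements therefore follow from section~\ref{operators}.
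\end{proof}

\section{Equal coefficients}\label{equal}

In this section $p=2$ and $L=(N/|M|)^{1/n}$, so that measures in $\cala_N^=$ are sums of point masses $L^{-n}$.

\subsection{Rounding}

The first lemma is a variant of a theorem of Kane \cite{Kane}. We include a short proof.

\begin{lemma}\label{chebyshev}
There is an integer $k_0=k_0(n,m)$ with the following property. Let $\gamma$ be a signed measure of integer mass $k$ on a closed ball $B\subset\RR^n$. Suppose that $\int P\,d\gamma\ge k_0\max_BP$ for every polynomial $P$ that is nonnegative on $B$. Then there are $\xi_1,\dots,\xi_k\in B$ with $\int P\,d\gamma=\sum_jP(\xi_j)$ for all polynomials $P$.
\end{lemma}

\begin{proof}
We may take $B$ to be the unit ball. Let $E:B\to\RR^D$ list the nonconstant monomials, and let $S_j$ be the set of sums of $j$ values of $E$. The first partial derivatives of $E$ at interior points span $\RR^D$, so the sum map on $B^D$ is a submersion somewhere. Hence $S_D$ contains a ball, and $S_{jD}$ contains a ball $j$ times as large. Choose $k_0$ so that $S_{k_0}$ contains a closed ball of radius $R=D\operatorname{diam}S_1$. Its center $y_0$ is the moment vector of a sum $\gamma_0$ of $k_0$ unit masses.

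By hypothesis, $\gamma-\gamma_0$ is nonnegative on nonnegative polynomials. By separation, its moment vector $y$ lies in $(k-k_0)\operatorname{conv}S_1$. The Shapley-Folkman lemma writes $y$ as a sum of $k-k_0$ points of $\operatorname{conv}S_1$, all but at most $D$ of them in $S_1$. Thus $y=y_1+z$, with $y_1\in S_{k-k_0}$ and $|z|\le R$. The moment vector of $\gamma$ is $y_1+(y_0+z)$, which is in $S_k$.
\end{proof}

\begin{prop}\label{rounding}
Let $\sft=\sft_0$. Let $\Sigma\subset M$ be compact and connected, and let $\Omega\supset\Sigma$ be open. For $N\to\infty$ along some sequence, let $\nu_N$ be nonnegative measures with these properties.
\begin{enumerate}
\item[(a)] Outside $\Sigma$, $\nu_N$ is a sum of point masses $L^{-n}$. On a fixed nonempty open set, $\nu_N=1$.
\item[(b)] $U_N=L^\beta\sft(1-\nu_N)$ tends to $0$ weakly in $L^2$, and $U_N=V_N+R_N$ with $\{R_N\}$ precompact.
\end{enumerate}
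Then, with $C$ depending only on $M$ and $\sft$,
\[
\limsup L^\beta\sigma_N^=\le\limsup\|V_N\|_2+C|\Omega|^{1/2}+C\limsup\|V_N\|_{L^2(\Omega)} .
\]
\end{prop}

\begin{proof}
For a fixed measurable set $E$, (b) gives $\int_EU_NR_N\to0$, and so $\|U_N\|_{L^2(E)}\le\|V_N\|_{L^2(E)}+o(1)$. It is therefore enough to prove the bound with $U_N$ in place of $V_N$. Also,
\[
|M|-\nu_N(M)=L^{-\beta}\langle U_N,(\sft^{-1})^*1\rangle=o(L^{-\beta}).
\]
By adding to $\nu_N$ a multiple of a fixed cutoff in the open set from (a), we may assume that $\nu_N(M)=|M|$. This changes $U_N$ by $o(1)$ in norm and preserves nonnegativity for large $N$.

\emph{The local scale.} Let $W=1+|U_N|$, and let $\delta>0$ be a small constant, fixed below. Define $r(x)>0$ by
\begin{equation}\label{scale}
\int_MW(y)\bigl(r(x)+d(x,y)/100\bigr)^{-n-\beta}dy=\delta L^\beta .
\end{equation}
The integral decreases strictly from $\infty$ to $0$ as a function of $r(x)$, so $r$ is well defined. By the triangle inequality, $r$ is $\frac1{100}$-Lipschitz. Since $W$ is bounded in $L^1$, $r\to0$ uniformly as $N\to\infty$. Since $W\ge1$, we have $Lr\ge c\,\delta^{-1/\beta}$.

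Let $v$ be supported in $B(x,4r)$, $r=r(x)$, with $|\nabla^jv|\le C_jr^{-j}$ for all $j$. The operator $(\sft^{-1})^*$ has order $\beta$. Fourier inversion gives $|(\sft^{-1})^*v|\le Cr^{-\beta}$, and by (\ref{dyadic}) the kernel is $\calo(d^{-n-\beta})$. Thus $|(\sft^{-1})^*v(y)|\le Cr^n(r+d(x,y))^{-n-\beta}$. By (\ref{scale}),
\begin{equation}\label{equi}
\Bigl|\int v\,d(1-\nu_N)\Bigr|=L^{-\beta}|\langle U_N,(\sft^{-1})^*v\rangle|\le C\delta r^n .
\end{equation}

\emph{The cells.} Choose a maximal family of disjoint open balls $B_j=B(x_j,r_j)$ with $x_j\in\Sigma$ and $r_j=r(x_j)$. By the Lipschitz bound, the balls $3B_j$ cover $\Sigma$, and each $7B_j$ meets a bounded number of the others. Partition $\bigcup3B_j$ into Borel sets $C_j$ with $B_j\subset C_j\subset3B_j$. By (a), $\sum_jL^n\nu_N(C_j)$ is an integer.

Join $i$ and $j$ when $3B_i$ meets $3B_j$. This graph is connected because $\Sigma$ is. Take a rooted spanning tree and work from the leaves to the root. At each vertex, pass the fractional part of its current mass to its parent, by subtracting from the one and adding to the other a point mass located in both balls. We obtain
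\[
L^n\nu_N|_{\bigcup C_j}=\sum_j\gamma_j,\qquad \gamma_j=L^n\nu_N|_{C_j}+t_j ,
\]
where $t_j$ is supported in $3B_j$, $\|t_j\|\le C$, and every $\gamma_j$ has integer mass.

\emph{The new centers.} Use normal coordinates at $x_j$. Let $P$ be a polynomial that is nonnegative, with maximum $1$, on the closure of $3B_j$. Let $\theta_j$ be a fixed cutoff scaled to $B_j$. By equivalence of norms on polynomials, $\int P\theta_j\ge cr_j^n$. Hence (\ref{equi}) gives
\[
\int P\,d\gamma_j\ge L^n\int P\theta_j\,d\nu_N-C\ge(c-C\delta)(Lr_j)^n-C .
\]
Fix $\delta$ so small that the right side is at least $k_0$. By Lemma~\ref{chebyshev}, we can replace each $\gamma_j$ by a sum of unit masses with the same integrals of polynomials. This turns $\nu_N$ into a measure $\mu_N\in\cala_N^=$.

Applying (\ref{equi}) to a cutoff equal to $1$ on $3B_j$ shows that $L^{-n}\|\gamma_j\|\le Cr_j^n$. By Lemma~\ref{molecule},
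\[
\|\sft(\nu_N-\mu_N)\|_2^2\le C\sum_jr_j^{2\beta+n}\le C\int_{\bigcup B_j}r(x)^{2\beta}dx .
\]
For $x\in\bigcup B_j$ and large $N$, the part of the integral (\ref{scale}) over $M\setminus\Omega$ is bounded independently of $N$, and so is less than $\frac12\delta L^\beta$. The rest is at most $Cr(x)^{-\beta}\calm(W\chi_\Omega)(x)$. Thus $(Lr)^\beta\le C\calm(W\chi_\Omega)$ on $\bigcup B_j$. The maximal theorem yields $L^\beta\|\sft(\nu_N-\mu_N)\|_2\le C\|W\|_{L^2(\Omega)}$, and the proposition follows.
\end{proof}

\subsection{Weak limits of optimal errors}

Lemma~\ref{completion} is not available for equal coefficients. Moving the centers takes its place.

\begin{lemma}\label{weak}
Let $\sft$ be any potential operator, and let $\mu_N$ attain $\sigma_N^=$. If $U_N=L^\beta\sft(1-\mu_N)$ is bounded in $L^2$, then it tends to $0$ weakly.
\end{lemma}

\begin{proof}
Suppose that $U_N\to U$ weakly along a subsequence. Let $v$ be smooth with $\int v=0$, and let $\Phi_t$ be the flow of a smooth vector field $Z$ with $\operatorname{div}Z=v$. Then $\Phi_{t*}1=1-tv+\calo(t^2)$. With $t=L^{-\beta}$,
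\[
L^\beta\sft(1-\Phi_{t*}\mu_N)=\widetilde U_N+\sft v+o(1),\qquad \widetilde U_N=L^\beta\sft\Phi_{t*}(1-\mu_N).
\]
For a smooth $e$, the function $w_t=\sft_0\Phi_{t*}e$ satisfies $\partial_tw_t=-\sft_0\operatorname{div}(Z\,\sft_0^{-1}w_t)$. The operator on the right has order $1$ and a purely imaginary principal symbol, so its symmetric part is bounded. Hence $\|\sft_0\Phi_{t*}e\|_2\le\exp(Ct)\|\sft_0e\|_2$. By density this holds for measures too.

It follows that $\widetilde U_N$ is bounded, and testing against smooth functions shows that its weak limit is also $U$. Since $\sfk$ is compact, we get $\|\widetilde U_N\|_2^2\le\|U_N\|_2^2+o(1)$. Now $\Phi_{t*}\mu_N$ is in $\cala_N^=$, so minimality gives
\[
0\le2\langle U,\sft v\rangle+\|\sft v\|_2^2 .
\]
Each $U_N$, and hence $U$, lies in the closure of the space of these functions $\sft v$. Letting $\sft v\to-U$ shows that $U=0$.
\end{proof}

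\section{Asymptotic formulas and optimal centers}\label{theorems}

\subsection{Direct estimates}

\begin{prop}\label{upper}
For every measure $\nu$, $\limsup N^{\beta/n}\sigma_N(\nu)\le\kappa\|\nu'\|_\tau$. If $\nu$ is a positive continuous function, the same holds for $\sigma_N^+$ and $\kappa^+$.
\end{prop}

\begin{proof}
By Proposition~\ref{jackson}, we may assume that $\nu'\ne0$. Fix a small $\eps>0$. Choose $\mu\in\cala_{N_0}$ of mass $1$ on the torus, and $u=c+\sft_\flat(1-\mu)$, with $N_0^{\beta/n}\|u\|_p\le\kappa+\eps$.

Apply Vitali's covering theorem at the Lebesgue points of $\nu'$. It gives finitely many charts $F_i$ mapping sets $O_i$ with disjoint closures onto small balls $D_i\subset Q$ about $0$, and numbers $c_i\ne0$, such that $\sum c_i\chi_{O_i}$ is as close to $\nu'$ in $L^1$ as we wish. It is then also close in $L^\tau$. We may take the $dF_i$ as close to isometries as we wish; in particular, $F_i^{-1}$ is an $\eps$-similarity of ratio $1$. With suitable cutoffs $\vartheta_i$ in $D_i$, we therefore have
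\[
\nu_0:=\sum_ic_i(F_i^{-1})_*\vartheta_i,\quad\|\nu'-\nu_0\|_1\le\eps^{1+\beta/n},\qquad
S:=\sum_i|c_i|^\tau|D_i|\le\|\nu'\|_\tau^\tau+\eps .
\]
Given $N$, put
\[
k_i=\Bigl\lfloor\Bigl(\frac{(1-\eps)N|c_i|^\tau}{N_0S}\Bigr)^{1/n}\Bigr\rfloor,\qquad
\mu_N=\sum_ic_i(F_i^{-1})_*(\vartheta_i\mu^{(k_i)}).
\]
The measure $\mu^{(k_i)}$ has at most $(1+o(1))N_0k_i^n|D_i|$ atoms in $D_i$. Hence $\mu_N\in\cala_N$ for large $N$.

Write $u_k(x)=u(kx)$. By (\ref{tile}) and Lemma~\ref{transplant}, $N^{\beta/n}\sft(\nu_0-\mu_N)=V_N+R_N$, where
\[
V_N=\sum_ic_iN^{\beta/n}k_i^{-\beta}\,(\vartheta_iu_{k_i}+\sfe_iu_{k_i})\circ F_i
\]
and $\{R_N\}$ is precompact. The terms coming from the constant $c$ are bounded multiples of fixed functions, and have been included in $R_N$. The summands of $V_N$ have disjoint supports, and $\|u_k\|_{L^p(D_i)}\to|D_i|^{1/p}\|u\|_p$. Since $1-\tau\beta/n=\tau/p$,
\begin{align*}
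\limsup\|V_N\|_p&\le(1+C\eps)(N_0S)^{\beta/n}\|u\|_p\,\bigl|\bigl(|c_i|^{\tau/p}|D_i|^{1/p}\bigr)_i\bigr|_p\\
&\le(1+C\eps)(\kappa+\eps)S^{1/\tau}.
\end{align*}
Apply Lemma~\ref{completion} with $\eta=\eps$, use that $\sigma_N$ is nonincreasing in $N$, and let $\eps\to0$.

In the second case take $\mu\ge0$. By continuity, we may choose the $c_i$ positive and slightly below the values of $\nu$ on $O_i$, so that $\nu-\nu_0$ has a positive lower bound. The rest is unchanged.
\end{proof}

\subsection{Inverse estimates and the main theorem}

For $\mu_N\in\cala_N$, let $\rho_N=\frac1N\sum_{\xi\in\supp\mu_N}\delta_\xi$ be the distribution of the centers. The lower bound below holds for any limiting distribution. In it, $0/0$ means $0$.

\begin{prop}\label{lower}
Suppose that $\rho_N\to\rho$ weak-$*$ along a subsequence. Then, along that subsequence,
\[
\liminf N^{\beta/n}\|\sft(\nu-\mu_N)\|_p\ge\kappa\,\bigl\|\nu'/(\rho')^{\beta/n}\bigr\|_p .
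\]
If $\mu_N\ge0$ and $\nu$ is a positive continuous function, $\kappa$ may be replaced by $\kappa^+$.
\end{prop}

\begin{proof}
Let $U_N=N^{\beta/n}\sft(\nu-\mu_N)$. We may assume that $\|U_N\|_p$ has a finite limit $A$. If $p<\infty$, we may also assume that $|U_N|^p$ converges weak-$*$ to a measure $\cale$, and we put $w=(\cale')^{1/p}$. If $p=\infty$, put $w=A$. In both cases $\|w\|_p\le A$. It suffices to prove that
\begin{equation}\label{local}
\kappa|\nu'(x)|\le\rho'(x)^{\beta/n}w(x)
\end{equation}
at each Lebesgue point $x$ of $\nu$, $\rho$ and (if $p<\infty$) $\cale$ at which $\nu'(x)\ne0$.

Fix $\eta>0$ and a small $\eps>0$. Let $F$ be a chart at $x$, and let $\vartheta$ be a cutoff in $Q$ with $\int\vartheta\ge1-\eps$. For small $r$, the map $F/r$ is an $\eps$-similarity of ratio $1/r$ from $O=F^{-1}(rQ)$ onto $Q$. On the torus, define
\[
\nu_0=\frac{1-\eps}{\nu'(x)r^n}\,\vartheta\,(F/r)_*\nu,\qquad
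\tilde\mu_N=\frac{1-\eps}{\nu'(x)r^n}\,\vartheta\,(F/r)_*\mu_N .
\]
As $r\to0$, $\nu_0$ tends to $(1-\eps)\vartheta$ in total variation. Fix $r$ so small that
\[
\|1-\nu_0\|\le3\eps,\qquad\rho(\overline O)<(\rho'(x)+\eta)r^n,\qquad
\limsup\|U_N\|_{L^p(O)}\le(w(x)+\eps)r^{n/p}.
\]
For large $N$, the measure $\tilde\mu_N$ has at most $\widetilde N=\lceil(\rho'(x)+\eta)r^nN\rceil$ atoms. By Lemma~\ref{transplant}, $\widetilde N^{\beta/n}\sft_\flat(\nu_0-\tilde\mu_N)=V_N+R_N$, where $\{R_N\}$ is precompact and
\[
\limsup\|V_N\|_p\le(1+C\eps)(\rho'(x)+\eta)^{\beta/n}\,\frac{w(x)+\eps}{|\nu'(x)|}.
\]
Lemma~\ref{completion}, applied to the measure $1$ on the torus, and Lemma~\ref{kappa_lem} give
\[
(1+\eta)^{-\beta/n}\kappa\le\limsup\|V_N\|_p+C\eta^{-\beta/n}\eps .
\]
Letting $\eps\to0$ and then $\eta\to0$ proves (\ref{local}).

In the second case, $\tilde\mu_N\ge0$ and $\nu_0\to(1-\eps)\vartheta$ uniformly. Thus $1-\nu_0\ge\eps/2$ for small $r$, and the same argument applies.
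\end{proof}

\begin{theorem}\label{main_thm}
Let $1\le p\le\infty$, $\beta>n/p'$ and $1/\tau=\beta/n+1/p$. Let $\sft$ be a potential operator on $M$, for instance convolution on $\sph^n$ with an SBF of the form (\ref{class}). Then, for every finite signed measure $\nu$,
\[
\lim_{N\to\infty}N^{\beta/n}\sigma_N(\nu)=\kappa\,\|\nu'\|_\tau .
\]
If $\nu'\ne0$, $\mu_N\in\cala_N$, and $\|\sft(\nu-\mu_N)\|_p/\sigma_N(\nu)\to1$, then
\[
\rho_N\to|\nu'|^\tau\big/\textstyle\int_M|\nu'|^\tau\qquad\text{weak-}* .
\]
If $\nu$ is a positive continuous function, both statements also hold with $\sigma_N^+$, $\kappa^+$ and $\cala_N^+$.
\end{theorem}

\begin{proof}
Every subsequence of $\rho_N$ has a weak-$*$ limit point $\rho$, of mass at most $1$. If $\|\nu'/(\rho')^{\beta/n}\|_p$ is finite, H\"older's inequality gives
\[
\|\nu'\|_\tau\le\bigl\|\nu'/(\rho')^{\beta/n}\bigr\|_p\Bigl(\int_M\rho'\Bigr)^{\beta/n}\le\bigl\|\nu'/(\rho')^{\beta/n}\bigr\|_p .
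\]
With Propositions~\ref{upper} and~\ref{lower}, this proves the limit formula. For asymptotically best $\mu_N$, both inequalities must be equalities, since $\kappa>0$. Equality in the second means that $\int\rho'=1$, so $\rho=\rho'$. Equality in the first means that $\rho'$ is proportional to $|\nu'|^\tau$. Thus the limit point is unique.
\end{proof}

The theorem gives a saturation result for individual functions, with no condition on the centers.

\begin{cor}
Let $\phi$ be an SBF of the form (\ref{class}), and let $f=\phi\ast\nu$. Networks with $N$ centers approximate $f$ in $L^p$ with error $o(N^{-\beta/n})$ along some sequence of $N$ if and only if $\nu$ is singular. In particular, this never happens if $f\ne0$ and $\sfl_n^\beta f\in L^1$.
\end{cor}

It also measures the gain from adapting the centers. By Proposition~\ref{lower}, equidistributed centers give a normalized error of at least $\kappa|\sph^n|^{\beta/n}\|\nu'\|_p$ in the limit. This exceeds $\kappa\|\nu'\|_\tau$ unless $|\nu'|$ is constant.

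\subsection{The limit for equal coefficients}

\begin{theorem}\label{equal_thm}
Let $p=2$ and $\beta>n/2$. For every potential operator on $M$,
\[
\lim_{N\to\infty}N^{\beta/n}\sigma_N^==\kappa^=\,|M|^{\beta/n+1/2}.
\]
\end{theorem}

\begin{proof}
We must show that $L^\beta\sigma_N^=\to\kappa^=|M|^{1/2}$, where $L=(N/|M|)^{1/n}$. Suppose this is known for $\sft_0$. Then the normalized minimal errors for $\sft$ and for $\sft_0$ are bounded, and by Lemma~\ref{weak} they tend to $0$ weakly. On such sequences $I+\sfk$ and its inverse change the norm by $o(1)$, so the two normalized minima differ by $o(1)$. We may therefore take $\sft=\sft_0$. All charts below preserve volume.

\emph{Upper bound.} Fix a small $\eps>0$. Choose $\mu\in\cala^=_{N_0}$ on the torus so that $u=\sft_\flat(1-\mu)$ satisfies $N_0^{\beta/n}\|u\|_2\le\kappa^=+\eps$. By Vitali's theorem, choose finitely many charts $F_i$, defined near the disjoint closures of sets $O_i$ and mapping $O_i$ onto small balls $D_i$ about $0$. We require that $F_i^{-1}$ be an $\eps$-similarity of ratio $1$ and that $|M\setminus\bigcup O_i|<\eps$.

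Take cutoffs $\vartheta_i$ in $D_i$ equal to $1$ on smaller concentric open balls $D_i^-$, so large that $\Sigma=M\setminus\bigcup F_i^{-1}(D_i^-)$ has volume less than $\eps$. This set is connected because $n\ge2$. Let $\Omega\supset\Sigma$ be open, with $|\Omega|<\eps$. Put
\[
k=\lceil LN_0^{-1/n}\rceil,\qquad s=LN_0^{-1/n}/k,\qquad H_i(y)=F_i^{-1}(y/s),
\]
so that $s\le1$ and $s\to1$. For large $N$, define
\[
\nu_N=1-s^{-n}\sum_iH_{i*}\bigl(\vartheta_i(1-\mu^{(k)})\bigr).
\]
Since $s^{-n}H_{i*}1=1$ and $s^{-n}(N_0k^n)^{-1}=L^{-n}$, this measure is nonnegative and satisfies (a) of Proposition~\ref{rounding}. By (\ref{tile}) and Lemma~\ref{transplant}, $L^\beta\sft(1-\nu_N)=V_N+R_N$, where $\{R_N\}$ is precompact and
\[
V_N=N_0^{\beta/n}\sum_i(\vartheta_iu_k+\sfe_iu_k)\circ H_i^{-1},\qquad u_k(x)=u(kx).
\]
Because $u$ has mean zero, $u_k\to0$ weakly. Hence $L^\beta(1-\nu_N)\to0$ as distributions, and (b) holds. Finally, $u(t\,\cdot)^2$ tends to $\|u\|_2^2$ weakly in $L^1_{\rm loc}$ as $t\to\infty$. Therefore
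\[
\limsup\|V_N\|_2\le(1+C\eps)(\kappa^=+\eps)|M|^{1/2},\qquad\limsup\|V_N\|_{L^2(\Omega)}\le C\eps^{1/2}.
\]
Apply Proposition~\ref{rounding} and let $\eps\to0$.

\emph{Lower bound.} Let $\mu_N$ be minimizers and $U_N=L^\beta\sft(1-\mu_N)$. By the upper bound and Lemma~\ref{weak}, $U_N\to0$ weakly. Pass to a subsequence along which $\|U_N\|_2$ tends to its lower limit and $U_N^2\to\cale$ weak-$*$. Choose a Lebesgue point $x$ of $\cale$ with $\cale'(x)\le\cale(M)/|M|$, and a chart $F$ at $x$. We must show that $\kappa^=\le\cale'(x)^{1/2}$.

Let $\vartheta$ be a cutoff in $Q$ equal to $1$ on a concentric open cube $Q^-$ of volume greater than $1-\eps$. Put $\Sigma=\TT^n\setminus Q^-$, and take an open $\Omega\supset\Sigma$ with $|\overline\Omega|<\eps$. For a small fixed $r$, set
\[
\widetilde N=\lfloor(Lr)^n\rfloor,\qquad r_N=\widetilde N^{1/n}/L,\qquad\theta=\vartheta\circ(F/r),
\]
so that $r_N\le r$ and $r_N\to r$. On the torus, for large $N$, define
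\[
\tilde\nu_N=1-r_N^{-n}(F/r_N)_*\bigl(\theta(1-\mu_N)\bigr).
\]
This measure is nonnegative. It equals $1$ on a fixed neighborhood of $\partial Q$, and in $Q^-$ it is a sum of point masses $1/\widetilde N$. By Lemma~\ref{transplant},
\[
\widetilde N^{\beta/n}\sft_\flat(1-\tilde\nu_N)=V_N+R_N,\qquad V_N=(\theta U_N+\sfe U_N)\circ(F/r_N)^{-1},
\]
with $\{R_N\}$ precompact. The left side tends to $0$ weakly, because $L^\beta(1-\mu_N)\to0$ as distributions. Since $x$ is a Lebesgue point of $\cale$, for $r$ small enough we have
\[
\limsup\|V_N\|_2^2\le\cale'(x)+C\eps,\qquad\limsup\|V_N\|^2_{L^2(\Omega)}\le C\eps ,
\]
with $C$ independent of $\eps$ and $r$. On the torus, $\widetilde N^{\beta/n}\sigma^=_{\widetilde N}\ge\kappa^=$ by definition. Proposition~\ref{rounding} therefore gives $\kappa^=\le\cale'(x)^{1/2}+C\eps^{1/2}$. Let $\eps\to0$.
\end{proof}

\subsection{The constants in dimensions 8 and 24}

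Let $\Lambda$ be the $E_8$ lattice or the Leech lattice. Each is self-dual and has covolume $1$. Write $\zeta_\Lambda(z)=\sum_{0\ne y\in\Lambda}|y|^{-z}$, continued analytically in $z$.

We use the following result of Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}, by which they prove the universal optimality of $\Lambda$. \emph{For each $t>0$ there is a real radial Schwartz function $v$ on $\RR^n$ such that}
\begin{equation}\label{magic}
v(y)\le e^{-t|y|^2}\ \ (y\ne0),\qquad\hat v\ge0,\qquad\hat v(0)-v(0)=\sum_{0\ne y\in\Lambda}e^{-t|y|^2}.
\end{equation}
Here $\hat v(x)=\int v(y)e^{-2\pi ix\cdot y}dy$.

\begin{theorem}\label{constants}
If $p=2$, $\beta>n/2$, and $n=8$ or $24$, then
\[
\kappa^+=\kappa^==(2\pi)^{-\beta}\zeta_\Lambda(2\beta)^{1/2}.
\]
\end{theorem}

\begin{proof}
Let $\mu=\sum_{j=1}^Na_j\delta_{\xi_j}$ be a probability measure on $\TT^n$, and let $L=N^{1/n}$. We use $v$ as a function of the frequency. By Poisson summation and the Cauchy-Schwarz inequality,
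\[
\sum_{k\in\ZZ^n}v(k/L)|\hat\mu(k)|^2=N\sum_{i,j}a_ia_j\sum_{l\in\ZZ^n}\hat v\bigl(L(\xi_i-\xi_j+l)\bigr)\ge N\hat v(0)\sum_ja_j^2\ge\hat v(0).
\]
Subtracting the term $k=0$ and using (\ref{magic}), we get
\[
\sum_{k\ne0}e^{-t|k/L|^2}|\hat\mu(k)|^2\ge\sum_{0\ne y\in\Lambda}e^{-t|y|^2}.
\]
Integration against $t^{\beta-1}dt/\Gamma(\beta)$ gives $(2\pi L)^{2\beta}\|\sft_\flat(1-\mu)\|_2^2\ge\zeta_\Lambda(2\beta)$.

In standard coordinates, $\Lambda$ contains $L\ZZ^n$, with $L=2$ for $E_8$ and $L=\sqrt8$ for the Leech lattice. Put equal masses at the $L^n$ points of $L^{-1}\Lambda/\ZZ^n$. Then $\hat\mu$ is the indicator function of $L\Lambda$, and equality holds.
\end{proof}

\subsection{Applications}

\paragraph{Quadrature.} Take $\sft=(1-\Delta)^{-\beta/2}$, or $\sfl_n^{-\beta}$ on the sphere. By duality, $\|\sft(1-\mu)\|_p$ is the worst-case error of the quadrature rule $\mu$ on the unit ball of the Bessel-potential space $H^{p'}_\beta$. Theorem~\ref{main_thm} shows that the least error with $N$ nodes is asymptotic to
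\[
\kappa\,|M|^{\beta/n+1/p}N^{-\beta/n}.
\]
Thus the manifold enters only through its volume. The same holds with $\kappa^+$ for nonnegative weights and, when $p=2$, with $\kappa^=$ for equal weights. For $p=2$ and $n=8,24$, Theorem~\ref{constants} shows that nonnegative weights are asymptotically no better than equal ones.

\paragraph{Sums of distances.} Let $V_\alpha$ be the mean of $|x-y|^\alpha$ over $\sph^n\times\sph^n$, the distance being Euclidean. For $0<\alpha<2$, put
\[
c_{n,\alpha}=-2^{n+\alpha}\pi^{n/2}\,\Gamma(\tfrac{n+\alpha}2)\big/\Gamma(-\tfrac\alpha2)>0 .
\]

\begin{theorem}\label{distances}
Let $n\ge2$ and $0<\alpha<2$. Then
\[
\max_{\xi_1,\dots,\xi_N\in\sph^n}\sum_{i,j}|\xi_i-\xi_j|^\alpha=V_\alpha N^2+\bigl(C_{n,\alpha}+o(1)\bigr)|\sph^n|^{\alpha/n}N^{1-\alpha/n},
\]
where $C_{n,\alpha}=-c_{n,\alpha}(\kappa^=)^2<0$ and $\kappa^=$ corresponds to $\beta=(n+\alpha)/2$. If $n=8$ or $24$, then $C_{n,\alpha}=\zeta_\Lambda(-\alpha)$.
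\end{theorem}

\begin{proof}
The kernel $-|x-y|^\alpha$ is a thin-plate spline. For $\ell\ge1$, its Fourier-Legendre coefficients are $c_{n,\alpha}\Gamma(\ell-\frac\alpha2)/\Gamma(\ell+n+\frac\alpha2)$; see \cite[\S3]{MNPW}. Let $\hat\phi(\ell)$ be the square root of this ratio of Gamma functions, and let $\hat\phi(0)=1$. By Stirling's series and section~\ref{operators}, $\phi$ has the form (\ref{class}). For $\mu\in\cala_N^=$, the measure $1-\mu$ has mass $0$, and so
\[
c_{n,\alpha}\|\phi\ast(1-\mu)\|_2^2=|\sph^n|^2\Bigl(V_\alpha-N^{-2}\sum_{i,j}|\xi_i-\xi_j|^\alpha\Bigr).
\]
Now apply Theorem~\ref{equal_thm}. The last statement follows from Theorem~\ref{constants} and the invariance of $\pi^{-z/2}\Gamma(z/2)\zeta_\Lambda(z)$ under $z\mapsto n-z$.
\end{proof}

Stolarsky's identity \cite{Stolarsky} says that the squared $L^2$ spherical cap discrepancy of $\xi_1,\dots,\xi_N$ is a dimensional constant times $V_1-N^{-2}\sum_{i,j}|\xi_i-\xi_j|$. Taking $\alpha=1$ gives the following.

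\begin{cor}
If $D_N$ is the least $L^2$ cap discrepancy of $N$ points on $\sph^n$, $n\ge2$, then $N^{1/2+1/(2n)}D_N$ has a finite, positive limit.
\end{cor}

\paragraph{ReLU networks.} For networks $\sum_{j=1}^Na_j\max(x\cdot\xi_j,0)$, the rate $N^{-(n+3)/(2n)}$ is known; see \cite{SX}. In $L^2(\sph^n)$ it can now be made exact for each target function.

\begin{cor}
Let $f(x)=\int|x\cdot\xi|\,d\nu(\xi)$, with $\nu$ an even measure on $\sph^n$. The least $L^2$ error in approximating $f$ by such networks is
\[
\bigl(c_n\|\nu'\|_{2n/(2n+3)}+o(1)\bigr)N^{-(n+3)/(2n)},
\]
where $c_n>0$ depends only on $n$.
\end{cor}

\begin{proof}
The odd part of a network is linear and can be removed with two more terms. We may therefore use the kernel $|x\cdot\xi|$ on $M=\sph^n/\{\pm1\}$. For even $\ell$, its coefficients have modulus $\pi^{(n-1)/2}|\Gamma(\frac{\ell-1}2)|/\Gamma(\frac{\ell+n+2}2)$, and their signs do not affect $L^2$ norms. These moduli define a multiple of a potential operator on $M$ with $\beta=(n+3)/2$. Apply Theorem~\ref{main_thm}.
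\end{proof}

\section{Concluding Remarks}

Several of the ideas used here have precedents. The form of (\ref{main}), including the disappearance of the singular part, is modeled on Zador's theorem \cite{GL}. Proving lower bounds at Lebesgue points of limit measures is the blow-up method of Fonseca and M\"uller \cite{FM}, and Proposition~\ref{lower} has a counterpart for optimal location problems in \cite{BJR}. Local reproduction of polynomials is the basis of \cite{DR}. Asymptotically optimal cubature on Euclidean domains, and the appearance of the Epstein zeta function for lattice rules, go back to Sobolev and his school \cite{SV}. The question of whether asymptotic constants depend only on the volume is discussed by Novak \cite{Novak}.

The closest relatives of Theorem~\ref{equal_thm} concern singular energies. Next-order limits were obtained by Petrache and Serfaty \cite{PS} for Riesz exponents $n-2\le s<n$ in $\RR^n$, by B\'etermin and Sandier \cite{BetSan} for the logarithmic energy on $\sph^2$, and by Hardin, Saff, Simanek and Su \cite{HSSS} for $0<s<n$ on flat tori. Proposition~\ref{rounding} plays the part that screening plays in \cite{PS}, but it needs no extension to a second-order equation and applies to every $\beta>n/2$. Universal optimality was used to identify Riesz constants in \cite{PS2}.

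Some questions are not settled here. We do not know whether $\kappa=\kappa^+$, so for signed coefficients the constant is given only by (\ref{kappa}), even when $n=8$ or $24$. For $n=2$, functions satisfying (\ref{magic}) for the hexagonal lattice would determine $\kappa^+$ and $\kappa^=$ in the same way, after approximating that lattice by rational ones. We have not treated Riesz energies with $s\ge0$, which correspond to $\beta\le n/2$. Finally, Gaussians and multiquadrics have no homogeneous principal symbol and lie outside the present method.

\end{document}
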